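\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pf}{\noindent\textbf{Proof. }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
\textbf{\Large The Einstein Relation for a Driven Tracer in Symmetric Exclusion in Every Dimension via a Fukushima - Dirichlet Decomposition}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\textbf{A.M.S. Subject Classification}: Primary: 60K35, 82C22. Secondary: 60J55, 82C70, 93E20.

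\bigskip

\textbf{Abstract.} A tagged particle in a symmetric exclusion process on $\Z^d$ is pulled by a small force $\lambda$. The Einstein relation predicts the velocity $D\lambda+o(|\lambda|)$, where $D$ is the self-diffusion matrix in equilibrium. This was known for $d\ge3$. We prove it in every dimension, at every density and for every finite range jump law with $D\neq0$. The convergence holds in $L^1$, uniformly over all times $t\gg|\lambda|^{-2}$. Following an idea of Gozzi and Russo, we carry a Fukushima - Dirichlet decomposition of the displacement from the unperturbed process to the perturbed one. For $d\ge2$ the method covers arbitrary small controls and yields a verification theorem for the largest attainable velocity.

\section{Introduction}

The Einstein relation links the velocity that a particle gains under a small force to the way it diffuses when no force acts. We prove it for a tagged particle, the \emph{tracer}, in the symmetric exclusion process. Loulakis \cite{Lo} established it in dimension $d\ge3$. As far as we know it has since remained open in the plane, and on the line for jump laws that let particles pass each other. We settle both cases.

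The method comes from stochastic control. Gozzi and Russo \cite{GR1,GR2} prove verification theorems for value functions that are only $C^{0,1}$. They split such a function, evaluated along a diffusion, into a martingale and a remainder orthogonal to martingales. They identify the remainder through smooth approximations, for the uncontrolled dynamics only. Girsanov's theorem then shows that a change of drift adds exactly one term, the pairing of the gradient with that change. Convergence of the approximating gradients along controlled paths never has to be checked.

The Einstein relation is a statement of the same kind. The function is the harmonic coordinate of the tracer, the approximations are local functions of the configuration, and the additional term is $D\lambda$. However, on times much longer than $|\lambda|^{-2}$ the Girsanov density degenerates, and errors that are small in equilibrium need not stay small. Two ingredients overcome this. One is an approximation of the gradient of the harmonic coordinate by local fields whose divergence is \emph{exactly} zero. The other is an estimate, uniform in time, on the density of particles around the driven tracer. The latter is the step that reaches low dimensions.

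Section \ref{STAT} states the results and reviews related ones, and Section \ref{NOT} fixes notation. In Section \ref{PROOF} we prove a general response formula under a hypothesis on the density, and in Section \ref{FEED} we apply it to optimal controls. The hypothesis is verified for $d\ge2$ in Section \ref{APP1} and for $d=1$ in Section \ref{APP2}. Section \ref{COMP} compares our approach with earlier ones.

\section{The statement of the results}\label{STAT}

Put $\Z^d_*=\Z^d\setminus\{0\}$. The following is assumed throughout.

\begin{Hypothesis}\label{hp:p}
\begin{enumerate}
\item $p$ is a symmetric probability on $\Z^d_*$ whose support $S$ is finite and generates $\Z^d$.
\item If $d=1$, then $S\neq\{-1,1\}$.
\item The density $\rho$ belongs to $(0,1)$.
\end{enumerate}
\end{Hypothesis}

A particle at $x$ jumps to $x+z$ at rate $p(z)$ if that site is empty. The tracer uses instead the rates $p(z)e^{\lambda\cdot z}$, where $\lambda\in\R^d$. Its position is $X_t$, with $X_0=0$, and the configuration seen from it is $\eta_t\in\Omega=\{0,1\}^{\Z^d_*}$. Let $\nu_\alpha$ be the Bernoulli product measure of density $\alpha$. The law of $\eta_0$ is $\nu=\nu_\rho$, and $\E^\lambda$ denotes expectation.

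A \emph{bond} is a pair $b=\{x,y\}\subset\Z^d_*$ with $y-x\in S$. A \emph{move} is a bond or a jump $z\in S$ of the tracer. Each move $a$ has a map $T_a:\Omega\to\Omega$, a rate $c_a$ and an inverse $\bar a$:
\begin{itemize}
\item $T_b$ exchanges $\eta_x$ and $\eta_y$, $c_b=p(y-x)$ and $\bar b=b$;
\item $(T_z\eta)_x=\eta_{x+z}$ for $x\ne-z$, $(T_z\eta)_{-z}=\eta_z$, $c_z=p(z)(1-\eta_z)$ and $\bar z=-z$.
\end{itemize}
A function is \emph{local} if it depends on finitely many coordinates. With $\nabla_ag=g\circ T_a-g$, the generator of $\eta_t$ acts on local functions by
\[
L_\lambda g=\sum_bc_b\nabla_bg+\sum_zc_ze^{\lambda\cdot z}\nabla_zg .
\]

A \emph{field} is a family $\Phi=(\Phi_a)$ of functions on $\Omega$ such that $\Phi_{\bar a}\circ T_a=-\Phi_a$. It is \emph{local} if its components are local and only finitely many are nonzero. Examples are $\nabla g$ for local $g$ and, for $u\in\R^d$, the field $F^u$ given by $F^u_z=u\cdot z$, $F^u_b=0$. For a local field $\Theta$ we define the current $Y^\Theta_t$ as the sum of $\Theta_a(\eta_{s-})$ over the moves $a$ performed at times $s\le t$. Thus $Y_t^{F^u}=u\cdot X_t$.

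Let $\mathcal H$ be the Hilbert space of fields of finite norm for
\[
\langle\Phi,\Psi\rangle=\sum_a\int c_a\Phi_a\Psi_a\,d\nu .
\]
Let $\mathcal G$ be the closure of $\{\nabla g:g\text{ local}\}$, and let $\Pi$ be the orthogonal projection onto $\mathcal G^\perp$. The classical result in equilibrium is the following, see \cite{KV,Sp} and \cite[Ch.~6]{KLO}.

\begin{Theorem}\label{th:KV}
For $\lambda=0$, $X_t/\sqrt t$ converges in law to a centered Gaussian vector. Its covariance $D$ is positive definite, and
\[
u\cdot Du=\inf_{g\ \mathrm{local}}\|F^u+\nabla g\|^2=\|\Pi F^u\|^2 .
\]
\end{Theorem}

Our main result is the next one.

\begin{Theorem}\label{th:E}
Let $d\ge1$, and let $|\lambda|\to0$ and $|\lambda|^2t\to\infty$ in an arbitrary way. Then, for every local field $\Theta$,
\begin{equation}\label{eq:resp}
\frac1{|\lambda|}\,\E^\lambda\Big|\frac{Y_t^\Theta}t-\langle F^\lambda,\Pi\Theta\rangle\Big|\longrightarrow0 .
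\end{equation}
In particular the Einstein relation holds:
\begin{equation}\label{eq:E}
\lim_{\lambda\to0}\ \frac1{|\lambda|}\ \limsup_{t\to\infty}\ \E^\lambda\Big|\frac{X_t}t-D\lambda\Big|=0 .
\end{equation}
\end{Theorem}

For $d\ge2$ the force may be replaced by any control. For $0<\delta\le1/2$ let $\mathcal Z_\delta$ be the set of predictable processes $\beta=(\beta_z(s))_{z\in S}$ with $|\beta_z(s)|\le\delta$. Under the law $\PP^\beta$ the tracer jumps by $z$ with intensity $c_z(1+\beta_z(s))$, and the other rates are unchanged. For $u\in\R^d$ consider the value
\[
\mathcal V(\delta,t)=\sup_{\beta\in\mathcal Z_\delta}\frac1t\,\E^\beta[u\cdot X_t].
\]

\begin{Theorem}\label{th:V}
Let $d\ge2$, $\delta\to0$ and $\delta^2t\to\infty$. Then
\[
\frac{\mathcal V(\delta,t)}\delta\longrightarrow v:=\sum_{z\in S}\int c_z\,|(\Pi F^u)_z|\,d\nu .
\]
For local $g$, the feedback $\beta_z(s)=\delta\operatorname{sgn}(u\cdot z+\nabla_zg(\eta_{s-}))$ attains this limit up to an error at most $3\|F^u+\nabla g-\Pi F^u\|$.
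\end{Theorem}

\begin{Remark}\rm
Since $D$ is positive definite, (\ref{eq:E}) shows that the tracer is ballistic for small $\lambda\ne0$: $\liminf_t\E^\lambda[\lambda\cdot X_t]/t>0$. We do not prove that $X_t/t$ converges for fixed $\lambda$, and we obtain no rate in (\ref{eq:E}). For $d=1$ we treat constant forces only.
\end{Remark}

\subsection{Other Einstein relations}

Each known result depends on a mechanism that keeps the environment of the driven particle near equilibrium.

\begin{itemize}
\item \emph{(Short times).} Lebowitz and Rost \cite{LR} treat times of order $|\lambda|^{-2}$, where the Girsanov density has a nondegenerate limit. Their argument is very general but does not reach longer times.

\item \emph{(Mixing).} Komorowski and Olla \cite{KO} assume a spectral gap for the environment, which exclusion does not have. For static media with finite range of dependence, \cite{GMP,GGN} use regeneration times. Mathieu and Piatnitski \cite{MP} relate the Einstein relation in such media to the continuity of steady states.

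\item \emph{(Transient dimensions).} The closest work is \cite{Lo}, which treats our model for $d\ge3$.

\item \emph{(Single file motion).} If $d=1$ and $S=\{-1,1\}$, particles keep their order and $D=0$. The driven tracer then moves on the scale $\sqrt t$, and Landim, Olla and Volchan \cite{LOVo} proved a version of the relation on that scale. This is the only case excluded by item 2 of Hypothesis \ref{hp:p}.
\end{itemize}

\section{Notations}\label{NOT}

Constants $C$ depend only on $p$ and $\rho$, unless a subscript says otherwise. We put $R=\max_{z\in S}|z|$. The empirical measure of the environment is defined by $\pi_t(h)=t^{-1}\int_0^th(\eta_s)ds$. For a local field $\Phi$ set
\[
\dv\Phi=\sum_ac_a\Phi_a,\qquad\Gamma(\Phi)=\sum_ac_a\Phi_a^2 .
\]
Each $T_a$ preserves $\nu$, $T_{\bar a}=T_a^{-1}$ and $c_{\bar a}\circ T_a=c_a$. Hence, for local $g$,
\begin{equation}\label{eq:ibp}
\int g\dv\Phi\,d\nu=-\tfrac12\langle\nabla g,\Phi\rangle .
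\end{equation}
For the same reason the law $\PP$ of the process with $\lambda=0$ is invariant under time reversal, which replaces each move by its inverse.

Any two sites of $\Z^d_*$ at distance at most $r$ are joined by a path of at most $C_r$ bonds. Indeed, a passage $x\to0\to y$ with $x,y\in S$ and $y\ne\pm x$ can be replaced by $x\to x+y\to y$. If $y=-x$, Hypothesis \ref{hp:p} provides $w\in S\setminus\{x,-x\}$, and we make this detour from $x$ to $w$ and then from $w$ to $-x$. Consequently the transposition of two such sites is a product of at most $2C_r$ transpositions of bonds.

For $\beta\in\mathcal Z_\delta$, the density of $\PP^\beta$ with respect to $\PP$ up to time $t$ is
\[
Z_t^\beta=\exp\Big(-\int_0^t\sum_zc_z\beta_z\,ds\Big)\prod(1+\beta_z(s)),
\]
the product being over the times $s\le t$ and sizes $z$ of the jumps of the tracer. Since $(Z_t^\beta)^2=Z_t^{2\beta+\beta^2}\exp\int_0^t\sum_zc_z\beta_z^2ds$ and $\sum_zc_z\le1$,
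\begin{equation}\label{eq:gir}
\E[(Z^\beta_t)^2]\le e^{\delta^2t}.
\end{equation}
A constant force corresponds to $\beta_z=e^{\lambda\cdot z}-1$ and $\delta=\max_z|\beta_z|$, which is comparable to $|\lambda|$. We always take $\lambda\neq0$ so small that $\delta\le1/2$. A \emph{weak forcing} is a sequence of triples $(\delta,\beta,t)$ with $\beta\in\mathcal Z_\delta$, $\delta\to0$ and $\delta^2t\to\infty$. We omit the index of the sequence.

Finally, $q_s(x)$ is the transition function of the continuous time random walk on $\Z^d$ with rates $p$. Its Fourier transform is $e^{-s\psi}$, where $\psi(\theta)=\sum_zp(z)(1-\cos\theta\cdot z)$ is comparable to $|\theta|^2$ on $[-\pi,\pi]^d$. For $s\ge1$ and $z\in S$, Fourier inversion and Plancherel's identity give
\begin{equation}\label{eq:hk}
\begin{split}
&\sup_xq_s(x)\le Cs^{-d/2},\qquad\sup_x|q_s(x+z)-q_s(x)|\le Cs^{-(d+1)/2},\\
&\sum_x|q_s(x+z)-q_s(x)|^2\le Cs^{-d/2-1}.
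\end{split}
\end{equation}
If $d=1$, two integrations by parts in $\theta$ give also
\begin{equation}\label{eq:hk1}
|q_s(x+z)-q_s(x)|\le C/(s+x^2).
\end{equation}
The density around the tracer on the scale $2^K$ is the continuous function
\[
\varrho_K(\eta)=q_{4^K}(0)+\sum_{x\ne0}q_{4^K}(x)\eta_x .
\]

\section{Proof of the response formula}\label{PROOF}

In this section we consider a weak forcing with the following property.

\begin{Hypothesis}\label{hp:dens}
$\displaystyle\lim_{K\to\infty}\limsup\,\E^\beta\pi_t(|\varrho_K-\rho|)=0$, where the upper limit is taken along the forcing.
\end{Hypothesis}

For a local field $\Theta$ and a local function $g$ we write $\Theta^g=\Theta+\nabla g$. By the definition of $\Pi$, the norm $\|\Theta^g-\Pi\Theta\|$ can be made arbitrarily small.

\begin{Theorem}\label{th:gen}
Along a weak forcing that satisfies Hypothesis \ref{hp:dens}:
\begin{enumerate}
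\item[(i)] $\E^\beta|\pi_t(h)-\nu(h)|\to0$ for every local function $h$;
\item[(ii)] for every local field $\Theta$ and local function $g$,
\[
\limsup\frac1{\delta t}\,\E^\beta\Big|Y^\Theta_t-\int_0^t\sum_z\beta_z(s)\,(c_z\Theta^g_z)(\eta_s)\,ds\Big|\le2\|\Theta^g-\Pi\Theta\| .
\]
\end{enumerate}
\end{Theorem}

We need a decomposition of the current, a bound on its remainder, and an approximation result. The decomposition is the analogue of the fundamental identity in \cite{GR1}.

\begin{Lemma}\label{lm:id}
Let $J$ be a local field with $\dv J=0$. Under $\PP^\beta$,
\begin{equation}\label{eq:id}
\begin{split}
Y_t^\Theta={}&g(\eta_0)-g(\eta_t)+M_t+\int_0^t\sum_z\beta_z(s)(c_z\Theta^g_z)(\eta_s)\,ds\\
&+\int_0^t\dv(\Theta^g-J)(\eta_s)\,ds,
\end{split}
\end{equation}
where $M$ is a martingale with $\E^\beta M_t^2\le C_{\Theta,g}\,t$.
\end{Lemma}

\pf We have $Y_t^{\Theta^g}=Y_t^\Theta+g(\eta_t)-g(\eta_0)$. This process has bounded jumps at a bounded rate. Its compensator has density $\dv\Theta^g+\sum_z\beta_zc_z\Theta_z^g$, and $\dv\Theta^g=\dv(\Theta^g-J)$.\qed

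The last term of (\ref{eq:id}) is estimated in equilibrium, by forward and backward martingales as in \cite{LZ}, and the estimate is then transferred to $\PP^\beta$.

\begin{Lemma}\label{lm:rem}
For every local field $\Phi$, $\beta\in\mathcal Z_\delta$, $t>0$ and $\gamma\in(0,1]$,
\begin{equation}\label{eq:rem}
\E^\beta|\pi_t(\dv\Phi)|\le\frac{2\delta^2+4/t}\gamma+\frac\gamma2\,\E^\beta\pi_t(\Gamma(\Phi))+C_\Phi\gamma^2 .
\end{equation}
\end{Lemma}

\pf Let $V_\Phi=\sum_ac_a(1-e^{\Phi_a})$. Under $\PP$ the process $\exp(Y_t^\Phi+t\pi_t(V_\Phi))$ is a martingale of mean one. Time reversal changes the sign of $Y_t^\Phi$ and preserves $\pi_t$, so $\exp(-Y_t^\Phi+t\pi_t(V_\Phi))$ has mean one too. By the Cauchy - Schwarz inequality, $\E\exp(t\pi_t(V_\Phi))\le1$. The same inequality and (\ref{eq:gir}) give
\[
\E^\beta\exp\big(\tfrac t2\pi_t(V_\Phi)\big)\le e^{\delta^2t/2}.
\]
From $x^+\le\log(1+e^x)$ and Jensen's inequality we get $\E^\beta[\pi_t(V_\Phi)^+]\le\delta^2+2/t$. Apply this to $\gamma\Phi$ and $-\gamma\Phi$. Since
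\[
\big|V_{\mp\gamma\Phi}\mp\gamma\dv\Phi+\tfrac12\gamma^2\Gamma(\Phi)\big|\le C_\Phi\gamma^3,
\]
we have
\[
\gamma|\pi_t(\dv\Phi)|\le\pi_t(V_{\gamma\Phi})^++\pi_t(V_{-\gamma\Phi})^++\tfrac12\gamma^2\pi_t(\Gamma(\Phi))+C_\Phi\gamma^3,
\]
and (\ref{eq:rem}) follows.\qed

\begin{Proposition}\label{pr:app}
The local fields $J$ with $\dv J=0$ are dense in $\mathcal G^\perp$.
\end{Proposition}

We postpone the proof to Subsection \ref{APPROX}.

\medskip
\noindent\textbf{Proof of Theorem \ref{th:gen}.} (i) The probability measures on $\Omega$ form a compact metric space. Let $\pi$ be a limit in law of $\pi_t$ along a subsequence. Taking $\gamma=\delta$ in (\ref{eq:rem}) shows that $\pi(\dv\Phi)=0$ a.s.\ for every local field $\Phi$. Choose the field whose only nonzero component is $\Phi_b=\nabla_bh$, with $h$ the indicator of a cylinder. It follows that $\pi$ is a.s.\ invariant under every $T_b$, hence under all finite permutations.

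By de Finetti's theorem, $\pi=\int\nu_\alpha\,m(d\alpha)$ for a random probability $m$. As $\varrho_K\to\alpha$ in $L^2(\nu_\alpha)$, Hypothesis \ref{hp:dens} gives
\[
\E\int|\alpha-\rho|\,m(d\alpha)=\lim_K\E\,\pi(|\varrho_K-\rho|)=0 .
\]
So $\pi=\nu$ a.s., which proves (i).

(ii) Let $J$ be local with $\dv J=0$ and put $\Phi=\Theta^g-J$. After division by $\delta t$, the terms $g(\eta_0)-g(\eta_t)$ and $M_t$ in (\ref{eq:id}) tend to zero in $L^1$, because $\delta^2t\to\infty$. By (i), $\E^\beta\pi_t(\Gamma(\Phi))\to\|\Phi\|^2$. Hence (\ref{eq:rem}) with $\gamma=\delta/\varepsilon$ yields
\[
\limsup\frac1\delta\,\E^\beta|\pi_t(\dv\Phi)|\le\inf_{\varepsilon>0}\Big(2\varepsilon+\frac{\|\Phi\|^2}{2\varepsilon}\Big)=2\|\Theta^g-J\| .
\]
The left side of (ii) does not involve $J$. We let $J\to\Pi\Theta$, using Proposition \ref{pr:app}.\qed

\noindent\textbf{Proof of Theorem \ref{th:E}.} Constant forces satisfy Hypothesis \ref{hp:dens}, by Propositions \ref{pr:d2} and \ref{pr:d1} below. Since $\beta_z=\lambda\cdot z+O(|\lambda|^2)$, part (i) of Theorem \ref{th:gen} gives
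\[
\frac1t\int_0^t\sum_z\beta_z(c_z\Theta^g_z)(\eta_s)\,ds=\langle F^\lambda,\Theta^g\rangle+o(|\lambda|)\quad\text{in }L^1 .
\]
By part (ii), the upper limit of the expression in (\ref{eq:resp}) is at most $C\|\Theta^g-\Pi\Theta\|$, which is arbitrarily small. For $\Theta=F^u$, polarization in Theorem \ref{th:KV} gives $\langle F^\lambda,\Pi F^u\rangle=u\cdot D\lambda$. This proves (\ref{eq:E}).\qed

\begin{Remark}\rm
The field $\Pi\Theta$ is defined only $\nu$-a.e., and a steady state of the driven process may be singular with respect to $\nu$. The proof never evaluates $\Pi\Theta$ along the driven path. It is also essential that $\dv J$ vanish exactly. A small but fixed error would dominate the effect of order $\delta$ that we compute.
\end{Remark}

\subsection{Approximation by local fields of zero divergence}\label{APPROX}

Proposition \ref{pr:app} belongs to the family of theorems on closed forms that goes back to \cite{Va,Q}. For the tracer, a result of this kind underlies \cite{LOV2}. The expansion by degrees and the estimate of shifts by exchanges used below come from \cite{LOV1,LOV2}. We give a complete proof of the version we need.

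\medskip
\noindent\textbf{Proof of Proposition \ref{pr:app}.} By (\ref{eq:ibp}) the fields in question lie in $\mathcal G^\perp$. Let $\Psi\in\mathcal H$ be orthogonal to all of them. We must show that $\Psi\in\mathcal G$.

\emph{Step 1: a potential.} The rule $U(\dv\Phi)=-\frac12\langle\Psi,\Phi\rangle$, for local $\Phi$, is unambiguous. Extend $U$ to a linear functional on all local functions. Given a move $a$ and a local function $h$, form a field by placing $h$ at $a$ and $-h\circ T_{\bar a}$ at $\bar a$, adding the two if $a=\bar a$. For this field the rule reads
\begin{equation}\label{eq:U}
\int c_a\Psi_ah\,d\nu=U\big((c_ah)\circ T_{\bar a}-c_ah\big).
\end{equation}

For finite $A\subset\Z^d_*$ let $\xi_A=\prod_{x\in A}(\eta_x-\rho)/\sqrt{\rho(1-\rho)}$, and write $U(A)=U(\xi_A)$. Define the coefficients
\[
\hat\Psi_b(A)=\int\Psi_b\xi_A\,d\nu,\qquad\hat\Psi_z(A)=\int\Psi_z\xi_A\,d\nu(\cdot\,|\,\eta_z=0)\quad(z\notin A).
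\]
By Parseval's identity,
\[
\|\Psi\|^2=\sum_bc_b\sum_A\hat\Psi_b(A)^2+(1-\rho)\sum_zp(z)\sum_{A\not\ni z}\hat\Psi_z(A)^2 .
\]
We identify fields with their coefficients, and use this norm for arbitrary families of coefficients.

We have $\xi_A\circ T_{\bar a}=\xi_{\sigma_aA}$ for a permutation $\sigma_a$ of $\Z^d_*$. Here $\sigma_b$ is the transposition of $b$, while $\sigma_zx=x-z$ for $x\ne z$ and $\sigma_zz=-z$. For a function $W$ of finite sets put $\partial_aW(A)=W(\sigma_aA)-W(A)$ and, with $\kappa=\sqrt{\rho/(1-\rho)}$,
\[
(\mathbf dW)_b(A)=\partial_bW(A),\qquad(\mathbf dW)_z(A)=\partial_zW(A)-\kappa\,\partial_zW(A\cup\{z\})\quad(z\notin A).
\]
Since $1-\eta_z=(1-\rho)(1-\kappa\xi_{\{z\}})$, formula (\ref{eq:U}) says that $\Psi=\mathbf dU$. If $W$ has finite support, the same computation and (\ref{eq:ibp}) give $\mathbf dW=\nabla\sum_AW(A)\xi_A\in\mathcal G$. Finally set
\[
\mathcal E_n(W)=\sum_bc_b\sum_{|A|=n}\partial_bW(A)^2,
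\]
so that $\sum_n\mathcal E_n(U)\le\|\Psi\|^2$.

\emph{Step 2: shifts are controlled by exchanges.} We claim that
\begin{equation}\label{eq:shift}
\sum_{|A|=n}\partial_zW(A)^2\le Cn\,\mathcal E_n(W).
\end{equation}
Order $\Z^d_*$ by the value of $x\cdot z$, breaking ties arbitrarily. Then $\sigma_zx\prec x$ for all $x$. For $A=\{x_1\prec\dots\prec x_n\}$ let
\[
A_i=\{\sigma_zx_1,\dots,\sigma_zx_i,x_{i+1},\dots,x_n\}.
\]
The set $A_i$ is obtained from $A_{i-1}$ by transposing $x_i$ and $\sigma_zx_i$. The pair $(A_{i-1},x_i)$ determines $(A,i)$, because the points already moved are those preceding $x_i$. By the Cauchy - Schwarz inequality, the left side of (\ref{eq:shift}) is at most
\[
n\sum_x\sum_{|B|=n}\big(W(B^{x,\sigma_zx})-W(B)\big)^2,
\]
where the superscript denotes transposition. For $x\ne z$ the pairs $\{x,\sigma_zx\}$ are distinct bonds. The transposition of $z$ and $-z$ is a fixed finite product of transpositions of bonds. This proves (\ref{eq:shift}).

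\emph{Step 3: a single degree.} Let $W$ be supported on sets of cardinality $n$, with $\mathcal E_n(W)<\infty$. We show that $\mathbf dW\in\mathcal G$. This is trivial for $n=0$. For $n\ge1$, (\ref{eq:shift}) gives $\|\mathbf dW\|^2\le Cn\mathcal E_n(W)$. So it suffices to approximate $W$, in the sense of $\mathcal E_n$, by functions of finite support.

The sets of cardinality $n$ form a graph $\mathcal X_n$ of bounded degree, with edges joining $A$ to $\sigma_bA\neq A$. Make $(\Z^d)^n$ a graph by letting one coordinate move by an element of $S$. Define $\phi:(\Z^d)^n\to\mathcal X_n$ by $\phi(x)=\{y_1,\dots,y_n\}$, where $y_i$ is the first of $x_i,x_i+e_1,\dots,x_i+ne_1$ that differs from $0,y_1,\dots,y_{i-1}$. The fibres of $\phi$ have bounded cardinality.

If two sets $A,B\in\mathcal X_n$ can be matched with displacements at most $r$, then $A\setminus B$ and $B\setminus A$ can be matched with displacements at most $nr$. By Section \ref{NOT}, $\phi$ therefore sends neighbours to sets at bounded distance in $\mathcal X_n$. Hence $W\circ\phi$ has finite Dirichlet energy on $(\Z^d)^n$.

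On this lattice, functions of finite support are dense for the energy. Indeed, a function of finite energy orthogonal to all of them is harmonic. Its increments in each direction are harmonic and square summable, so they vanish by the maximum principle. Choose finitely supported $w_k$ converging to $W\circ\phi$ in energy, and let $W_k(A)$ be the average of $w_k$ over the $n!$ orderings of $A$. The same average of $W\circ\phi$ is $W(A)$, and every edge of $\mathcal X_n$ lifts to $n!$ edges of the lattice. So $\mathcal E_n(W-W_k)\to0$.

\emph{Step 4: truncation of the degree.} Let $\chi_N(n)=\min(1,(2-n/N)^+)$ and $U_N(A)=\chi_N(|A|)U(A)$. By Step 3, $\mathbf dU_N\in\mathcal G$. The coefficients of $\mathbf dU_N$ are those of $\Psi$ multiplied by $\chi_N(|A|)$, apart from the additional term
\[
\kappa\big(\chi_N(|A|)-\chi_N(|A|+1)\big)\,\partial_zU(A\cup\{z\})
\]
in the component $z$. By (\ref{eq:shift}), the squared norm of these terms is at most $CN^{-2}\sum_{n\le2N}n\mathcal E_n(U)\le C\|\Psi\|^2/N$. Thus $\mathbf dU_N\to\Psi$, and $\Psi\in\mathcal G$.\qed

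\section{Optimal Feedback Controls}\label{FEED}

As in a verification argument, we now maximize the drift term of (\ref{eq:id}) pointwise in the control.

\medskip
\noindent\textbf{Proof of Theorem \ref{th:V}.} For $d\ge2$ every weak forcing satisfies Hypothesis \ref{hp:dens}, by Proposition \ref{pr:d2}. Take $\Theta=F^u$ and a local function $g$, and put
\[
\varepsilon=\|\Theta^g-\Pi\Theta\|,\qquad h=\sum_zc_z|\Theta^g_z| .
\]
The function $h$ is local, and $|\nu(h)-v|\le\varepsilon$ because $\sum_zc_z\le1$. For $\beta\in\mathcal Z_\delta$ we have $\sum_z\beta_zc_z\Theta_z^g\le\delta h$. Equality holds, for a.e.\ time, for the feedback in the statement. By Theorem \ref{th:gen}, every weak forcing satisfies
\[
\limsup\frac{\E^\beta[u\cdot X_t]}{\delta t}\le\nu(h)+2\varepsilon\le v+3\varepsilon,
\]
while for the feedback the lower limit is at least $v-3\varepsilon$. Apply the upper bound to controls within $\delta^2$ of the supremum defining $\mathcal V$, and let $\varepsilon\to0$.\qed

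\section{Application 1: arbitrary controls in dimension $d\ge2$}\label{APP1}

Here we verify Hypothesis \ref{hp:dens}. Let $\zeta_s\in\{0,1\}^{\Z^d}$ be the configuration in the fixed frame, with the tracer counted as a particle. Without control, $\zeta$ is a symmetric exclusion process, whose density solves a linear heat equation. The control adds a source located at the tracer. It only displaces mass, so it is felt through the \emph{gradient} of the heat kernel.

Fix $t\ge0$ and $K\ge0$. Put $\tau=t+4^K$ and $s_k=(\tau-4^k)^+$ for $k\ge K$, so that $s_K=t$. For $y\in\Z^d$ define
\[
B_k(y)=\int_{s_{k+1}}^{s_k}\sum_z\beta_z(s)c_z(\eta_s)\big[q_{\tau-s}(X_s+z-y)-q_{\tau-s}(X_s-y)\big]ds .
\]
This vanishes if $s_k=0$. Otherwise $4^k\le\tau-s\le4^{k+1}$ on the interval of integration.

\begin{Lemma}\label{lm:dens}
For every $d\ge1$ and $\beta\in\mathcal Z_\delta$,
\[
\E^\beta|\varrho_K(\eta_t)-\rho|\le C2^{-K/4}+\sum_{k\ge K}\E^\beta\sup_y|B_k(y)| .
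\]
\end{Lemma}

\pf Let $G_s(y)=\sum_xq_{\tau-s}(x-y)\zeta_s(x)$, so that $\varrho_K(\eta_t)=G_t(X_t)$. For fixed $y$, the time derivative of the kernel cancels the uncontrolled part of the generator. Hence
\[
G_{s_k}(y)-G_{s_{k+1}}(y)=M_k(y)+B_k(y),
\]
where $M_k(y)$ is the increment of a martingale over $[s_{k+1},s_k]$. This holds a.s.\ for all $y$ at once, and therefore
\begin{equation}\label{eq:tel}
\varrho_K(\eta_t)-\rho=G_0(X_t)-\rho+\sum_{k\ge K}\big(M_k(X_t)+B_k(X_t)\big).
\end{equation}

The values of $\zeta$ at $x$ and $x+z$ are exchanged with intensity at most $2p(z)$. Write $T=4^k$. By (\ref{eq:hk}), on $[s_{k+1},s_k]$ the martingale has jumps at most $CT^{-(d+1)/2}$ and predictable quadratic variation at most $CT^{-d/2}$. Let $r=d+8$ and let $(\mathcal F_s)$ be the filtration. The Burkholder - Rosenthal inequality gives
\[
\E^\beta\big[|M_k(y)|^r\,\big|\,\mathcal F_{s_{k+1}}\big]\le CT^{-rd/4}.
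\]

The point $X_t$ depends on the future, but it is not far from $X_{s_{k+1}}$: the expected distance is at most $CT$. Set $w(y)=(1+|y-X_{s_{k+1}}|/T)^{d+1}$. Then $w$ is $\mathcal F_{s_{k+1}}$-measurable, $\sum_y1/w(y)\le CT^d$, and $\E^\beta[w(X_t)^{1/(r-1)}]\le C$ because $d+1\le r-1$. Since
\[
|M_k(X_t)|\le w(X_t)^{1/r}\Big(\sum_y\frac{|M_k(y)|^r}{w(y)}\Big)^{1/r},
\]
H\"older's inequality yields
\[
\E^\beta|M_k(X_t)|\le CT^{-d/4+d/r}\le CT^{-1/8}=C2^{-k/4}.
\]

The variables $\zeta_0(x)$, $x\neq0$, are independent with mean $\rho$. So $G_0(y)-\rho$ has $L^r$ norm at most $C\tau^{-d/4}$. The same argument with $w(y)=(1+|y|/\tau)^{d+1}$ gives $\E^\beta|G_0(X_t)-\rho|\le C\tau^{-1/8}\le C2^{-K/4}$. We conclude by summing in (\ref{eq:tel}).\qed

\begin{Proposition}\label{pr:d2}
If $d\ge2$, then $\E^\beta|\varrho_K(\eta_t)-\rho|\le C2^{-K/4}$ for all $t$, $K$ and $\beta\in\mathcal Z_{1/2}$. Hence every weak forcing satisfies Hypothesis \ref{hp:dens}.
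\end{Proposition}

\pf By (\ref{eq:hk}), $|B_k(y)|\le C4^k\,4^{-k(d+1)/2}=C2^{-k(d-1)}$. Apply Lemma \ref{lm:dens}.\qed

\section{Application 2: a constant force in dimension one}\label{APP2}

For $d=1$ the preceding bound on $B_k$ is not summable. We have to show that the source does not stay long in one place. It acts only when there is an empty site within reach of the tracer, and at such times the tracer is able to move.

\begin{Lemma}\label{lm:occ}
Let $d=1$ and let the force $\lambda$ be constant. For every initial configuration and position of the tracer, every $n\ge1$, $z\in S$ and every interval $Q$ of at most $n$ sites,
\[
\E\int_0^{4n^2}1\{X_s\in Q,\ \eta_s(z)=0\}\,ds\le\frac{Cn}{\lambda^2}.
\]
\end{Lemma}

The proof uses the local free energy method of Holley and Stroock \cite{HS}, see also \cite{Fr}.

\medskip
\pf We may assume $Q\subset[-n,n]$. Put $T=4n^2$. Describe the state by $\omega\in\{0,1,*\}^{\Z}$, where $*$ marks the tracer. An \emph{edge} is a pair $e=\{x,x'\}\subset\Z$ with $x'-x\in S$, and $\omega^e$ is obtained by exchanging the two values. The rate $r_e(\omega)$ of this exchange is $p(x'-x)$ if neither value is $*$. It is $p(x'-x)e^{\lambda(x'-x)}$ if $\omega_x=*$ and $\omega_{x'}=0$. It is zero if the values are $*$ and $1$.

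For $m\ge1$ let $\Lambda_m=[-mR,mR]\cap\Z$. A \emph{pattern} on $\Lambda_m$ is a configuration there with at most one $*$. Let $\mu_m$ be the law at time $s$ of the restriction of $\omega$ to $\Lambda_m$. At the price of a factor $2$, we may mix the initial law with one that charges all patterns. Then all $\mu_m(\alpha)$ stay positive, since $\dot\mu_m(\alpha)\ge-C_m\mu_m(\alpha)$. For $e\subset\Lambda_m$ define
\[
f^m_e(\alpha)=r_e(\alpha)\mu_m(\alpha),\qquad I_e^m=\sum_\alpha\Big(\sqrt{f^m_e(\alpha)}-\sqrt{f^m_e(\alpha^e)}\Big)^2,\qquad I_m=\int_0^T\sum_{e\subset\Lambda_m}I_e^m\,ds .
\]
We shall use the inequality
\begin{equation}\label{eq:hel}
\Big(\sqrt{\textstyle\sum_ia_i}-\sqrt{\textstyle\sum_ib_i}\Big)^2\le\sum_i\big(\sqrt{a_i}-\sqrt{b_i}\big)^2\qquad(a_i,b_i\ge0).
\end{equation}
It shows that $I_e^m$ is nondecreasing in $m$. Also $I_m\le CmT$.

\emph{Step 1: the free energy.} Let $\iota_m(x)$ be the point of $\Lambda_m$ nearest to $x$, and
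\[
\mathcal A_m(s)=\sum_\alpha\mu_m(\alpha)\log\mu_m(\alpha)-2\lambda\,\E\,\iota_m(X_s).
\]
Then $|\mathcal A_m|\le Cm$. The derivative of $\mathcal A_m$ is a sum of contributions of the edges meeting $\Lambda_m$.

Let first $e\subset\Lambda_m$. If $r_e(\alpha)>0$, then $\log(r_e(\alpha)/r_e(\alpha^e))$ equals $2\lambda$ times the displacement of the tracer. So the contribution of $e$ is
\[
\sum_{\alpha:\,r_e(\alpha)>0}f_e^m(\alpha)\log\frac{f_e^m(\alpha^e)}{f_e^m(\alpha)}\le-I_e^m,
\]
where we used $\log x\le2(\sqrt x-1)$ and the symmetry $\alpha\leftrightarrow\alpha^e$.

Let now $e$ have exactly one endpoint $x$ in $\Lambda_m$. Then $e\subset\Lambda_{m+1}$. For a pattern $\alpha$ on $\Lambda_{m+1}$ write $f=f_e^{m+1}(\alpha)$ and $f'=f_e^{m+1}(\alpha^e)$. The contribution of $e$ is $\sum_\alpha f\,\ell(\alpha)$, where
\[
\ell(\alpha)=\log\frac{\mu_m(\alpha^e|_{\Lambda_m})}{\mu_m(\alpha|_{\Lambda_m})}-2\lambda\,(\text{change of }\iota_m(X)).
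\]
Since $\ell(\alpha^e)=-\ell(\alpha)$ and $(f-f')^+\le2\sqrt f\,|\sqrt f-\sqrt{f'}|$, it satisfies
\[
\sum_\alpha f\ell=\sum_\alpha(f-f')^+\ell\le2\sqrt{I_e^{m+1}}\,\Big(\sum_\alpha f(\ell^+)^2\Big)^{1/2}.
\]
The last sum is bounded by a constant. Indeed $(\log^+x)^2\le x$, the change of $\iota_m(X)$ is at most $R$, and
\[
\sum_\alpha\mu_{m+1}(\alpha)\frac{\mu_m(\alpha^e|_{\Lambda_m})}{\mu_m(\alpha|_{\Lambda_m})}\le3,
\]
because the two restrictions can differ only at $x$, where there are three possible values.

The number of such boundary edges is bounded. By monotonicity, the time integral of the sum of their $I_e^{m+1}$ is at most $I_{m+1}-I_m$. Integrating the derivative of $\mathcal A_m$ over $[0,T]$, we obtain
\begin{equation}\label{eq:HS}
I_m\le C_1m+C_1\sqrt{T(I_{m+1}-I_m)} .
\end{equation}

\emph{Step 2: the total dissipation.} For an integer $N\ge1$, (\ref{eq:HS}) implies
\[
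I_m\le C_1m+\frac N2(I_{m+1}-I_m)+\frac{C_1^2T}{2N}.
\]
Multiply by $\theta^m$, where $\theta=N/(N+1)$, and sum over $m\ge1$. All the series converge, and $\sum\theta^m(I_{m+1}-I_m)\le N^{-1}\sum\theta^mI_m$. Hence $\sum\theta^mI_m\le C(N^2+T)$. Since $I_m$ is nondecreasing and $\sum_{m\ge N}\theta^m\ge N/3$,
\begin{equation}\label{eq:diss}
I_N\le C(N+T/N).
\end{equation}

\emph{Step 3: an empty site near the tracer causes dissipation.} Fix $s$. For $y\neq0$ let $a_y(x)=\PP(X_s=x,\ \eta_s(y)=0)^{1/2}$, the probability referring to the driven process. If the sites involved lie in $\Lambda_N$, then (\ref{eq:hel}) gives
\begin{align*}
p(z)\,\big|e^{\lambda z/2}a_z(x)-e^{-\lambda z/2}a_{-z}(x+z)\big|^2&\le I^N_{\{x,x+z\}},\\
p(y'-y)\,|a_y(x)-a_{y'}(x)|^2&\le I^N_{\{x+y,x+y'\}}\qquad\text{for every bond }\{y,y'\}.
\end{align*}
Join $-z$ to $z$ by a fixed path of bonds in $\Z_*$. This is possible because $S\ne\{-1,1\}$. Use the second inequality, at the point $x+z$, along this path. With $N=C_2n$ for a large enough integer $C_2$, we get
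\[
\sum_{|x|\le2n}\big|a_z(x+z)-e^{\lambda z}a_z(x)\big|^2\le C\sum_{e\subset\Lambda_N}I_e^N .
\]
Let $\chi(x)=\min(1,(2-|x|/n)^+)$. Translation preserves the $\ell^2$ norm, and $\|a_z\|_{\ell^2}\le1$. Therefore
\begin{align*}
|e^{\lambda z}-1|\,\|\chi a_z\|_{\ell^2}&\le\big\|e^{\lambda z}\chi a_z-(\chi a_z)(\cdot+z)\big\|_{\ell^2}\\
&\le C\Big(\sum_{e\subset\Lambda_N}I^N_e\Big)^{1/2}+\frac Rn .
\end{align*}
Square and integrate over $[0,T]$. By (\ref{eq:diss}),
\[
\lambda^2\int_0^T\PP(|X_s|\le n,\ \eta_s(z)=0)\,ds\le C(I_N+T/n^2)\le Cn,
\]
which proves the lemma.\qed

\begin{Proposition}\label{pr:d1}
If $d=1$, then $\E^\lambda|\varrho_K(\eta_t)-\rho|\le C2^{-K/4}$ for all $t$, $K$ and all small $\lambda$. Hence constant forces satisfy Hypothesis \ref{hp:dens}.
\end{Proposition}

\pf Fix $k\ge K$ and put $n=2^k$. Partition $\Z$ into intervals $Q_j$ of $n$ sites, and let
\[
H_j=\int_{s_{k+1}}^{s_k}1\{X_s\in Q_j\}\sum_zc_z(\eta_s)\,ds .
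\]
By (\ref{eq:hk1}),
\[
\sup_y|B_k(y)|\le C|\lambda|\,n^{-2}\sup_jH_j .
\]
Write $H_j^2$ as twice an integral over ordered pairs of times, and condition on the earlier time. The Markov property and Lemma \ref{lm:occ} give $\E^\lambda H_j^2\le Cn\lambda^{-2}\,\E^\lambda H_j$. Moreover $\sum_jH_j\le3n^2$. Hence
\[
\E^\lambda\sup_jH_j\le\Big(\sum_j\E^\lambda H_j^2\Big)^{1/2}\le\frac{Cn^{3/2}}{|\lambda|}.
\]
The factors $|\lambda|$ cancel, and $\E^\lambda\sup_y|B_k(y)|\le C2^{-k/2}$. Apply Lemma \ref{lm:dens}.\qed

\section{Comparison with other results}\label{COMP}

\subsection{The short time result}

In the regime of \cite{LR}, the product $|\lambda|^2t$ is bounded. Then (\ref{eq:gir}) transfers every equilibrium convergence in probability to the driven process. This is also the situation of \cite{GR1}, where the horizon is fixed when the drift is changed. The mean displacement is then no larger than its fluctuations. Theorem \ref{th:E} starts where this regime ends, and puts no upper restriction on $t$.

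\subsection{The result in dimension $d\ge3$}

The force changes the law of the path by an entropy of order $|\lambda|^2t$. For $d\ge3$, keeping the density near a site away from $\rho$ has a cost of order $t$, so the entropy bound is able to fix the local density. For $d=2$ and $d=1$ the cost is only of order $t/\log t$ and $\sqrt t$, see \cite{La,CLL}. In these dimensions no bound of order $|\lambda|^2t$ can do so, however small $\lambda$ is. This explains why an additional argument is needed to go below the range of \cite{Lo}.

In our proof the entropy bound, in the form of Lemma \ref{lm:rem}, shows only that the environment is asymptotically exchangeable. Its density is fixed by Propositions \ref{pr:d2} and \ref{pr:d1}, which use the fact that the force acts on a single particle.

\subsection{Results on steady states}

Let $\mu_\lambda$ be any weak limit point of $\E^\lambda\pi_t$ as $t\to\infty$. It is invariant for the driven environment process. Theorems \ref{th:gen} and \ref{th:E} show that, in every dimension, $\mu_\lambda\to\nu$ as $\lambda\to0$ and
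\[
\int\sum_zz\,c_ze^{\lambda\cdot z}\,d\mu_\lambda=D\lambda+o(|\lambda|).
\]
These are the counterparts of results in \cite{GGN,MP} for static media, where regeneration times also give a law of large numbers at fixed $\lambda$. Our argument does not decide whether $\mu_\lambda$ is unique.

\end{document}
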